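\documentclass[11pt]{amsart}
\usepackage{hyperref}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\poly}{poly}

\begin{document}

\title[Derandomizing PPSZ]{Deterministic algorithms for $k$-SAT at the PPSZ bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fastest known algorithms for $k$-SAT are randomized. They descend from the algorithm of Paturi, Pudl\'{a}k, Saks \& Zane (2005), which runs in time $2^{(s_k + o(1)) n}$ with $s_k \approx 1 - 1.64/k$. Rolf (2005) derandomized it for formulas with a unique solution. For general formulas, the deterministic algorithms of Moser \& Scheder (2011) and Liu (2018) have exponent about $1 - 1.44/k$. We close this gap for every $k \geq 7$: for each $\epsilon > 0$, there is a deterministic algorithm for $k$-SAT running in time $O(2^{(s_k + \epsilon) n})$.

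Our method combines variable partitioning with codes that fool neighborhoods, following the approach of Harris (2018) to sums of juntas. We show that if solutions lie close together, then one of them belongs to a fixed sparse code. The redundancy of the code pays for the inferences that the nearby solutions spoil.

For $k \leq 6$ we do not reach the exponent $s_k$. We do obtain deterministic running times of $1.4893^n$, $1.5864^n$ and $1.6518^n$ for $k = 4, 5, 6$, improving on $1.4986^n$, $1.5995^n$ and $1.6665^n$.
\end{abstract}

\maketitle

\section{Introduction}
In the $k$-SAT problem we are given a conjunction $F$ of clauses on $n$ boolean variables, each clause having at most $k$ literals. We seek an assignment satisfying all of them, which we call a \emph{solution}. For fixed $k \geq 3$, we say that \emph{exponent $c$} is achieved if for every $\epsilon > 0$ there is an algorithm running in time $O(2^{(c + \epsilon) n})$.

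Two randomized paradigms dominate this problem. The local search of Sch\"{o}ning \cite{schoning} achieves exponent $c_k = \log_2 (2 - 2/k)$. The algorithm of Paturi, Pudl\'{a}k, Saks \& Zane \cite{ppsz}, known as PPSZ, visits the variables in a random order. It infers the value of a variable from a few clauses when it can, and otherwise it guesses. This achieves the smaller exponent
\begin{equation}
\label{sk-def}
s_k = 1 - \sum_{j=1}^{\infty} \frac{1}{j ((k-1) j + 1)}.
\end{equation}
The bound was proved in \cite{ppsz} for $k \geq 5$, and by Hertli \cite{hertli} for $k = 3, 4$. As $k$ grows we have $1 - s_k \sim \pi^2/(6k)$, whereas $1 - c_k \sim (\log_2 e)/k$. Later refinements \cite{hkzz, scheder} have lowered the randomized exponent by very small amounts.

A long-standing derandomization problem is to achieve exponent $s_k$ deterministically. Rolf \cite{rolf} did so for formulas with a unique solution. The obstacle for general formulas lies in the guesses. If a solution has other solutions nearby, then fewer of its values can be inferred, and every individual solution may require too many guesses. The randomized analysis recovers this loss by adding up the success probabilities of all the solutions. An algorithm which simply enumerates the guesses has no such sum to draw on.

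We overcome this with an idea from parallel derandomization. To optimize a sum of juntas, Harris \cite{harris} partitions the variables so that each junta has few variables in each part. The parts are then fixed one at a time, and on each part the fair coins are replaced by a short code which fools the relevant neighborhoods. We apply this scheme to the local changes that turn one solution into another. On a part of the partition, these changes act independently, so the values that extend to a solution contain a subcube. A sparse code can hit every such subcube, even though the algorithm does not know which one it is facing.

\subsection{Other derandomization approaches}
Three approaches have been used for deterministic $k$-SAT. The first replaces the random starting point of local search by a covering code \cite{dantsin}. Moser \& Scheder \cite{ms} completed this program and achieved exponent $c_k$. It was refined by Makino, Tamaki \& Yamamoto \cite{mty} for $k = 3$ and by Liu \cite{liu} for all $k$. Liu's are the best deterministic bounds known to us. His gain over $c_k$ shrinks rapidly with $k$.

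The second approach is that of Rolf \cite{rolf}, who draws the PPSZ order from a space of limited independence and enumerates the guesses. This needs a unique solution. One cannot reduce to that case through the isolation lemma of Calabro et al.\ \cite{cikp}, since their reduction is randomized and increases the clause width.

Finally, the polynomial method of Chan \& Williams \cite{chan-williams} achieves exponent $1 - \Omega(1/k)$ deterministically, even for counting solutions. It is not known to match the constant of either paradigm above.

\subsection{Our contributions and overview}
Our main result, Theorem~\ref{main-thm}, is that \emph{exponent $s_k$ can be achieved deterministically for every $k \geq 7$}, with no assumption on the number of solutions.

In Section~\ref{code-sec}, we construct two families of codes of constant length. One hits all subcubes while meeting each of them sparsely. The other selects about half of the coordinates while including a prescribed set.

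In Section~\ref{partition-sec}, we partition the variables into blocks and prove the key structural fact. There is a solution $\alpha$, together with a set $D$ of variables, such that $\alpha$ has no nearby solution agreeing with it on $D$. Furthermore, on each block $\alpha$ lies in a code with about one bit of redundancy for each variable of $D$ in that block.

In Section~\ref{ppsz-sec}, we give a deterministic version of PPSZ that uses this redundancy. A variable outside $D$ costs about $s_k$ bits of search, as in the randomized algorithm. A variable in $D$ costs $4/(k-1)$ bits, which is less than $s_k$ when $k \geq 7$.

In Section~\ref{small-sec}, we treat $k \leq 6$ by combining this algorithm with local search. Here we fall short of $s_k$. Table~\ref{tab} shows the resulting bounds; the gain over Liu's algorithm is substantial for $k = 4,5,6$ and negligible for $k = 3$.

\begin{table}[h]
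\centering
\begin{tabular}{c|ccc|c}
$k$ & Moser \& Scheder \cite{ms} & Liu \cite{liu} & This paper & PPSZ (randomized) \\
\hline
3 & 1.33334 & 1.32793 & 1.32791 & 1.30704 \\
4 & 1.50001 & 1.49857 & 1.48924 & 1.46899 \\
5 & 1.60001 & 1.59946 & 1.58636 & 1.56943 \\
6 & 1.66667 & 1.66646 & 1.65172 & 1.63788 \\
7 & 1.71429 & & 1.68753 & 1.68753
\end{tabular}
\medskip
\caption{Bases of the running times. We quote Liu's bounds for $k \leq 6$.}
\label{tab}
\end{table}

\subsection{Notation and conventions}
We fix $k \geq 3$ and $\epsilon \in (0,1)$ throughout. We use three further integer constants: a \emph{radius} $h$ and a number of \emph{stages} $C$, which are chosen in Lemma~\ref{open-lemma}, and a \emph{block size} $b$. We write $K = 12 b^2$, and we choose $b$ large enough that
\begin{equation}
\label{b-choice}
2 C (b+1) K \leq 2^{\epsilon b}.
\end{equation}
Asymptotic notation may hide a dependence on all of these constants.

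Two variables are \emph{adjacent} if they occur in a common clause. Distances, connectivity and balls refer to this graph. For an assignment $\alpha$ and a set $S$ of variables, $\alpha \oplus S$ is the assignment obtained by flipping the variables of $S$. We write $[b] = \{1, \dots, b\}$ and $x_+ = \max(x, 0)$.

\section{Codes for subcubes and neighborhoods}
\label{code-sec}
The objects in this section have constant size. It therefore suffices to prove that they exist, since an exhaustive search will then find them in constant time.

\subsection{Hitting subcubes}
A \emph{subcube of dimension $u$} is a subset of $\{0,1\}^b$ obtained by fixing the values of $b - u$ coordinates. There are $3^b$ subcubes in all.

\begin{definition}
A sequence of sets $\mathcal L_0, \dots, \mathcal L_b \subseteq \{0,1\}^b$ is a \emph{hitting family} if each $\mathcal L_{\ell}$ meets every subcube of dimension $\ell$.
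\end{definition}

Note that $\mathcal L_0$ must be the whole cube. The sets $\mathcal L_{\ell}$ are universal sets in the sense of \cite{nss}, and they also arise in coding for memories with defective cells \cite{kt}. We need a hitting family which is sparse inside every subcube.

\begin{proposition}
\label{hit-prop}
There is a hitting family $\mathcal H_0, \dots, \mathcal H_b$ such that every subcube of dimension $u$ contains at most $K 2^{(u - \ell)_+}$ points of $\mathcal H_{\ell}$.
\end{proposition}
\begin{proof}
Fix $\ell$, and put each point into $\mathcal H_{\ell}$ independently with probability $\min(1, 2 b 2^{-\ell})$. A given subcube of dimension $\ell$ is missed with probability at most $e^{-2b}$.

Now consider a subcube of dimension $u$, and let $R = 12 b 2^{(u - \ell)_+}$. The number of its points in $\mathcal H_{\ell}$ has mean at most $R/6$. By the Chernoff bound, this number exceeds $R$ with probability at most $(e/6)^R \leq 2^{-12 b}$. Since $3^b (e^{-2b} + 2^{-12b}) < 1$, some choice of $\mathcal H_{\ell}$ has both properties.
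\end{proof}

\subsection{Fooling neighborhoods}
Vectors $A(1), \dots, A(b) \in GF(2)^L$ define a probability space on $\{0,1\}^b$, in which we draw $y \in GF(2)^L$ uniformly and set coordinate $x$ to $A(x) \cdot y$. This space is uniform on any set of coordinates whose vectors are linearly independent; in the language of \cite{schulman, harris}, it \emph{fools} that neighborhood. Our algorithm will not know the neighborhood, so we use a short list of such spaces.

\begin{proposition}
\label{select-prop}
For each $\ell \in \{0, \dots, b\}$ there is a family $\mathcal Z_{\ell}$ of at most $K 2^{\ell}$ subsets of $[b]$ with the following property. For every $D \subseteq [b]$ with $|D| = \ell$, there is a probability distribution on sets $Z \in \mathcal Z_{\ell}$ such that $D \subseteq Z$ always holds, and $P(x \in Z) = 1/2$ for each $x \notin D$.
\end{proposition}
\begin{proof}
Let $L = \ell + \lceil \log_2 b \rceil + 2$. Call $A: [b] \rightarrow GF(2)^L$ \emph{good for $D$} if the vectors $A(x)$ for $x \in D$ are linearly independent, and their span contains no $A(x)$ with $x \notin D$. Draw $A$ uniformly, exposing the vectors of $D$ first. Each of the $b$ vectors must avoid a subspace of dimension at most $\ell$, so $A$ fails to be good with probability at most $b 2^{\ell - L} \leq 1/4$. As $2^b 4^{-b} < 1$, there is a list of $b$ maps $A$ which contains a good one for every $D$.

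Let $\mathcal Z_{\ell}$ consist of the sets $\{x \mid A(x) \cdot y = 1 \}$, where $A$ is in the list and $y \in GF(2)^L$. There are at most $b 2^L \leq 8 b^2 2^{\ell}$ of them. Given $D$, take a good $A$ and draw $y$ uniformly subject to $A(x) \cdot y = 1$ for all $x \in D$. Each remaining coordinate is then a fair coin.
\end{proof}

\section{Variable partitioning}
\label{partition-sec}

\subsection{Forming the blocks}
We first quote the sparsification lemma of Impagliazzo, Paturi \& Zane.

\begin{lemma}[\cite{ipz}]
\label{sparse-lemma}
There is a constant $c = c(k, \epsilon)$ and a deterministic algorithm which, in time $2^{\epsilon n} \poly(n)$, writes any $k$-CNF formula on $n$ variables as a disjunction of at most $2^{\epsilon n}$ $k$-CNF formulas, each having at most $c n$ clauses.
\end{lemma}

Let $\Delta = k c/\epsilon$.

\begin{definition}
A \emph{partitioned formula} is a $k$-CNF formula in which each variable occurs in at most $\Delta$ clauses, along with a partition of its variables into \emph{blocks} $B_1, \dots, B_N$ of size $b$. Any two variables of the same block must be at distance greater than $2h$.
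\end{definition}

We identify each block with $[b]$ in a fixed way.

\begin{proposition}
\label{reduce-prop}
Solving $k$-SAT on $n$ variables reduces deterministically, in time $2^{2 \epsilon n} \poly(n)$, to solving at most $2^{2 \epsilon n}$ partitioned formulas on $n + O(1)$ variables.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{sparse-lemma}. In each resulting formula, at most $\epsilon n$ variables occur in more than $\Delta$ clauses. We substitute values for these in all possible ways, discarding any formula with an empty clause. The substituted variables are kept as dummy variables, which occur in no clause.

Each variable now has $O(1)$ others within distance $2h$. A greedy coloring thus gives $O(1)$ classes, such that variables in the same class are at distance greater than $2h$. Pad each class with fewer than $b$ further dummy variables, and cut it into blocks.
\end{proof}

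From now on $F$ is a partitioned formula, and $n = Nb$ is its number of variables.

\subsection{Moves and defining sets}
The analysis of PPSZ does not need a solution to be unique. It only needs small connected changes to the solution to violate some clause. This motivates a local version of the defining variables of \cite{ppsz}.

\begin{definition}
A \emph{move} for a solution $\alpha$ is a non-empty connected set $S$ of at most $h$ variables such that $\alpha \oplus S$ is a solution. A set $D$ of variables is a \emph{defining set} for $\alpha$ if it meets every move for $\alpha$.
\end{definition}

The following lemma is the heart of the paper. It finds a solution whose defining set is matched, block by block, by the level of a code containing the solution.

\begin{lemma}
\label{path-lemma}
Let $\mathcal L_0, \dots, \mathcal L_b$ be any hitting family. If $F$ is satisfiable, then there is a solution $\alpha$ and a defining set $D$ for $\alpha$ such that, for every $i$,
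$$
\alpha|_{B_i} \in \mathcal L_{\ell_i} \qquad \text{where $\ell_i = |D \cap B_i|$.}
$$
\end{lemma}
\begin{proof}
We fix $\alpha$ one block at a time. Suppose the values on $B_1, \dots, B_{i-1}$ have been chosen and extend to a solution. Let $P_i \subseteq \{0,1\}^b$ be the non-empty set of patterns on $B_i$ which, along with these values, extend to a solution. Let $\ell_i$ be the largest dimension of a subcube contained in $P_i$. Then $P_i$ meets $\mathcal L_{\ell_i}$, and we choose $\alpha|_{B_i}$ in the intersection. At the end, $\alpha$ is a solution.

A move has diameter at most $h - 1$, so it has at most one variable in each block. For each move for $\alpha$, put into $D$ its variable in the block of least index that it meets. This gives a defining set.

We claim that $|D \cap B_i| \leq \ell_i$. For each $x \in D \cap B_i$, choose a move $S_x$ which contains $x$ and avoids $B_1, \dots, B_{i-1}$. Every variable of $S_x$ is within distance $h-1$ of $x$, and distinct variables of $B_i$ are at distance greater than $2h$. So the sets $S_x$ are disjoint and no clause meets two of them. Flipping any union of these sets therefore gives a solution. It agrees with $\alpha$ on $B_1, \dots, B_{i-1}$, and within $B_i$ exactly the corresponding variables $x$ are flipped. Thus $P_i$ contains a subcube of dimension $|D \cap B_i|$, which proves the claim.

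Finally, add arbitrary variables to $D$ until $|D \cap B_i| = \ell_i$ for each $i$. It remains a defining set.
\end{proof}

This construction is used only in the analysis. The algorithm never computes the sets $P_i$.

\section{Derandomizing PPSZ}
\label{ppsz-sec}

\subsection{The search procedure}
Let $\rho$ be a partial assignment and $z$ an unassigned variable. A value is \emph{allowed} for $z$ if some assignment to the ball of radius $h$ around $z$ gives $z$ that value, agrees with $\rho$, and satisfies all clauses contained in the ball. The ball has constant size, so this is easy to test. We say $z$ is \emph{open} if both values are allowed. If a solution $\alpha$ extends $\rho$, then $\alpha_z$ is always allowed.

A pattern on a set $Z$ of unassigned variables is \emph{allowed} if each of its values is allowed. We write $u(Z)$ for the number of open variables in $Z$. The allowed patterns on $Z$ form either the empty set or a subcube of dimension $u(Z)$.

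\begin{definition}
A \emph{plan} gives each block $B_i$ a \emph{time} $j_i \in \{0, \dots, C-1\}$, a \emph{level} $m_i \in \{0, \dots, b \}$, and a \emph{type}, which is either \emph{whole} or \emph{half}.
\end{definition}

Given a budget $M$, we run the following branching procedure for every plan. A branch is abandoned as soon as its charge exceeds $M$.

\begin{algorithm}[H]
\centering
\begin{algorithmic}[1]
\State Start with the empty assignment $\rho$ and charge zero.
\For{each block $B_i$ in order of increasing $j_i$, with ties broken by index}
\If{$B_i$ is whole}
\State Add $(u(B_i) - m_i)_+$ to the charge.
\State Branch over the allowed patterns on $B_i$ that lie in $\mathcal H_{m_i}$, extending $\rho$.
\Else
\State Branch over the sets $Z \in \mathcal Z_{m_i}$, viewed as subsets of $B_i$.
\State Add $m_i + u(Z)$ to the charge.
\State Branch over the allowed patterns on $Z$, extending $\rho$.
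\EndIf
\EndFor
\For{each remaining variable $z$, in order of index}
\State If $z$ is open, add one to the charge.
\State Branch over the allowed values for $z$, extending $\rho$.
\EndFor
\State Output $\rho$ if it satisfies $F$.
\end{algorithmic}
\caption{The search for a given plan and budget $M$}
\label{search-alg}
\end{algorithm}

\begin{proposition}
\label{time-prop}
Running Algorithm~\ref{search-alg} for all plans takes time $2^{M + \epsilon n} \poly(n)$.
\end{proposition}
\begin{proof}
Fix a plan. We view the search as a tree, in which one step handles one block or one remaining variable. Give a node with charge $t$ the weight $2^{-t}$.

At a whole block, Proposition~\ref{hit-prop} shows that the children of a node have total weight at most $K$ times its own. At a half block the ratio is at most $|\mathcal Z_{m_i}| 2^{-m_i} \leq K$. At a remaining variable it is at most one. So the nodes at any given depth have total weight at most $K^N$, and at most $K^N 2^M$ of them have charge at most $M$.

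The depth is at most $N + n$, and each node has $O(1)$ children, which are found in polynomial time. There are $(2 C (b+1))^N$ plans. The bound now follows from (\ref{b-choice}).
\end{proof}

\subsection{Random schedules}
Fix a solution $\alpha$ and a defining set $D$, and let $\ell_i = |D \cap B_i|$. We find a cheap branch leading to $\alpha$ by the probabilistic method. A \emph{random schedule} makes the following choices independently for each block $B_i$:
\begin{enumerate}
\item The time $j_i$ is uniform in $\{0, \dots, C-1\}$.
\item Independently of $j_i$, the block is half with probability $\frac{2}{k-1}$, and is whole otherwise.
\item If it is whole, then $Z_i = B_i$. If it is half, then $Z_i \in \mathcal Z_{\ell_i}$ is drawn from the distribution of Proposition~\ref{select-prop} for the set $D \cap B_i$, independently of $j_i$.
\end{enumerate}
We reveal $\alpha$ in the order used by Algorithm~\ref{search-alg}: first on the sets $Z_i$ in order of time, and then on the remaining variables one by one. The \emph{turn} of a variable is the moment just before its value is revealed.

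Define the \emph{stage} of a variable $y \in B_i$ to be $J(y) = j_i$ if $y \in Z_i$, and $J(y) = C$ otherwise. At the turn of $z$, all variables of smaller stage have been revealed. Let
$$
\theta = \frac{k-2}{k-1}, \qquad r_j = \frac{\theta j}{C}.
$$
A variable of $B_i$ lies in $Z_i$ with probability one if it is in $D$, and with probability $1 - \frac{1}{2} \cdot \frac{2}{k-1} = \theta$ otherwise. So for $j = 0, \dots, C$ we have
\begin{equation}
\label{stage-eq}
P(J(y) < j) = \begin{cases}
r_j & \text{if $y \notin D$,} \\
r_j/\theta & \text{if $y \in D$.}
\end{cases}
\end{equation}

We need some facts about the recurrence
$$
q_0(r) = 0, \qquad q_{i+1}(r) = r + (1-r) q_i(r)^{k-1}.
$$
These come from the analysis in \cite{ppsz}; we include a proof in Appendix~\ref{q-app}.

\begin{proposition}
\label{q-prop}
For $r \in [0, \theta]$, the sequence $q_i(r)$ increases to a limit $q(r)$. The function $q$ is continuous, and it satisfies $q(r) \leq r/\theta$, $q(\theta) = 1$, and $\int_0^{\theta} (1 - q(r)^{k-1}) \, dr = s_k$.
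\end{proposition}

The next lemma is the critical clause tree argument of \cite{ppsz}, adapted to our schedules.

\begin{lemma}
\label{open-lemma}
The constants $h$ and $C$ can be chosen, depending only on $k$ and $\epsilon$, so that each variable $z \notin D$ is open at its turn with probability at most $s_k + \epsilon$.
\end{lemma}
\begin{proof}
We build a rooted tree whose nodes are labeled by variables. The root has label $z$ and depth zero. For a node $v$, let $S_v$ be the set of labels on the path from the root to $v$. We will maintain that these labels are distinct and that $S_v$ is connected.

A node is \emph{terminal} if it has depth $h$ or its label is in $D$. Terminal nodes have no children. If $v$ is not terminal, then $S_v$ has at most $h$ variables and avoids $D$, so it is not a move. Hence $\alpha \oplus S_v$ violates some clause $\Gamma_v$. This clause has a variable in $S_v$, since $\alpha$ satisfies it. We give $v$ one child for each variable of $\Gamma_v$ outside $S_v$. There are at most $k-1$ of these, and each is adjacent to $S_v$. All labels, and all clauses $\Gamma_v$, lie in the ball of radius $h$ around $z$.

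Condition on $J(z) = j$. Call a non-root node \emph{closed} if its label has stage less than $j$, or if it is not terminal and all its children are closed.

We claim that if all children of the root are closed, then $z$ is not open at its turn. Otherwise, there is an assignment $\beta$ to the ball which has $\beta_z \neq \alpha_z$, satisfies every $\Gamma_v$, and agrees with $\alpha$ on all variables of the ball with stage less than $j$. Suppose $v$ is a non-terminal node whose children are all closed, and $\beta$ differs from $\alpha$ on all of $S_v$. This holds for the root. As $\beta$ satisfies $\Gamma_v$ and $\alpha \oplus S_v$ does not, they differ at some variable $y$ of $\Gamma_v$. Necessarily $y \notin S_v$, so $\beta_y \neq \alpha_y$ and hence $J(y) \geq j$. The child labeled $y$ is closed, so it is non-terminal and all its children are closed. We may thus descend forever in a finite tree, a contradiction.

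Next we bound the probability. Any two variables of the ball are within distance $2h$, so they belong to different blocks. Their stages are therefore independent, and the conditioning does not affect those other than $J(z)$. Write $r = r_j$. We show by induction from the bottom of the tree that a node at depth $i \geq 1$ is closed with probability at least $q_{h-i}(r)$.

This is trivial for $i = h$. If the label is in $D$, then by (\ref{stage-eq}) the node is closed with probability $r/\theta \geq q(r) \geq q_{h-i}(r)$. Now consider a non-terminal node. For each child, being closed is an increasing function of the independent events $J(y) < j$. By the FKG inequality, all children are closed with probability at least $q_{h-i-1}(r)^{k-1}$. The node's own label does not occur below it, so the node is closed with probability at least $r + (1-r) q_{h-i-1}(r)^{k-1} = q_{h-i}(r)$. This completes the induction.

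By FKG again, all children of the root are closed with probability at least $q_{h-1}(r_j)^{k-1}$. Averaging over $J(z)$ using (\ref{stage-eq}), we see that $z$ is open at its turn with probability at most
$$
\frac{\theta}{C} \sum_{j=0}^{C-1} \bigl( 1 - q_{h-1}(r_j)^{k-1} \bigr) + (1 - \theta) \bigl( 1 - q_{h-1}(\theta)^{k-1} \bigr).
$$
We now apply Proposition~\ref{q-prop}. For fixed $C$, as $h \rightarrow \infty$ this expression tends to the Riemann sum $\frac{\theta}{C} \sum_j (1 - q(r_j)^{k-1})$. That sum tends to $s_k$ as $C \rightarrow \infty$. So we choose $C$ first and then $h$.
\end{proof}

\subsection{The budget}
We can now determine the cost of the defining variables.

\begin{proposition}
\label{budget-prop}
Let $\alpha$ be a solution with defining set $D$, and let $\ell_i = |D \cap B_i|$. For some plan, Algorithm~\ref{search-alg} outputs a solution, provided either of the following holds:
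\begin{enumerate}
\item[(B1)] $M \geq (s_k + \epsilon)(n - |D|) + \frac{k+1}{k-1} |D|$.
\item[(B2)] $M \geq (s_k + \epsilon)(n - |D|) + \frac{4}{k-1} |D|$, and $\alpha|_{B_i} \in \mathcal H_{\ell_i}$ for all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Draw a random schedule, and form the plan with its times and types. Each half block gets level $\ell_i$. Each whole block gets level zero in case (B1), and level $\ell_i$ in case (B2). In both cases $\alpha|_{B_i} \in \mathcal H_{m_i}$ for every whole block. So, if we ignore the budget, the search has a branch that selects the sets $Z_i$ and the values of $\alpha$.

Let $g_i$ be the number of variables of $Z_i \setminus D$ which are open at their turn. When this branch reaches $B_i$, we have $u(Z_i) \leq \ell_i + g_i$. The charge for the block is therefore at most
$$
\begin{cases}
g_i + 2 \ell_i & \text{if it is half,} \\
g_i + \ell_i & \text{if it is whole, in case (B1),} \\
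g_i & \text{if it is whole, in case (B2).}
\end{cases}
$$
All variables of $D$ lie in the sets $Z_i$, so the final loop only charges for open variables outside $D$.

By Lemma~\ref{open-lemma}, the expected number of variables outside $D$ that are open at their turn is at most $(s_k + \epsilon)(n - |D|)$. A block is half with probability $\frac{2}{k-1}$. So the terms involving $\ell_i$ have total expectation $(1 + \frac{2}{k-1}) |D|$ in case (B1), and $\frac{4}{k-1} |D|$ in case (B2).

Thus some schedule has total charge at most $M$. As the charges are non-negative, its branch is never abandoned.
\end{proof}

\begin{theorem}
\label{main-thm}
For every $k \geq 7$ and $\epsilon > 0$, there is a deterministic algorithm for $k$-SAT running in time $O(2^{(s_k + \epsilon) n})$.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{reduce-prop}. On each partitioned formula, run Algorithm~\ref{search-alg} for all plans with budget $M = (s_k + \epsilon) n$. By Proposition~\ref{time-prop}, the total time is $2^{(s_k + 4 \epsilon) n} \poly(n)$. Any assignment that is output gives a solution.

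Suppose a partitioned formula is satisfiable. Apply Lemma~\ref{path-lemma} with the hitting family $\mathcal H_0, \dots, \mathcal H_b$ to get $\alpha$ and $D$. For $k \geq 7$, equation (\ref{sk-def}) gives
$$
s_k \geq 1 - \frac{\pi^2}{6(k-1)} > \frac{2}{3} \geq \frac{4}{k-1}.
$$
So condition (B2) holds whatever the size of $D$, and a solution is found. Rescaling $\epsilon$ finishes the proof.
\end{proof}

\subsection{Comparison with the randomized analysis}
In \cite{ppsz}, the cube is partitioned into subcubes that each contain one solution, and the analysis concentrates on orders in which the defining variables come early. Our half blocks play the second role: they place all of $D$ among the first $\theta$ fraction of the variables, in expectation.

The randomized analysis then recovers one bit for every defining variable, by summing over solutions. Lemma~\ref{path-lemma} is our replacement for this sum. It is essential there that the codes do not depend on the schedule, so that $\alpha$ is fixed before the schedule is drawn. The price is that we recover the bit only in whole blocks, where the code can be checked. This is why we need $k \geq 7$, where \cite{ppsz} needs $k \geq 5$.

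We do not know how to derandomize the argument of Hertli \cite{hertli}, in which the solution and the order are correlated more intricately. Nor do we match the small improvements of \cite{hkzz, scheder}.

\section{Application: smaller clause width}
\label{small-sec}
For $k \leq 6$, Algorithm~\ref{search-alg} is still fast when the defining set is small. When the defining set is large, Lemma~\ref{path-lemma} instead lets us speed up local search. This trade-off was introduced for randomized algorithms by Iwama \& Tamaki \cite{iwama-tamaki}. We use the following result as a subroutine.

\begin{theorem}[\cite{ms}]
\label{ms-thm}
For every $k \geq 3$ and $\delta > 0$, there is a deterministic algorithm which takes a $k$-CNF formula, an assignment $\beta$ and an integer $d$, and runs in time $(k - 1 + \delta)^d \poly(n)$. It finds a solution whenever one exists within Hamming distance $d$ of $\beta$.
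\end{theorem}

We choose $\delta$ so that, for $d \leq n$, this time is at most $(k-1)^d 2^{\epsilon n} \poly(n)$. The starting points will come from blockwise covering codes as in \cite{dantsin}, except that we cover subcubes instead of points.

\begin{proposition}
\label{cover-prop}
For each $\ell \in \{0, \dots, b\}$, there is a set $\mathcal C_{\ell} \subseteq \{0,1\}^b$ and an integer $d_{\ell} \in \{0, \dots, b\}$ such that every subcube of dimension $\ell$ has a point within Hamming distance $d_{\ell}$ of $\mathcal C_{\ell}$, and
$$
|\mathcal C_{\ell}| (k-1)^{d_{\ell}} \leq K 2^{c_k (b - \ell)}.
$$
\end{proposition}
\begin{proof}
Let $w = b - \ell$. A uniformly random point is at distance $d$ from a given subcube of dimension $\ell$ with probability $p_d = \binom{w}{d} 2^{-w}$. By the binomial theorem, $\sum_{d=0}^w p_d (k-1)^{-d} = 2^{-c_k w}$. So some value $d = d_{\ell}$ has $p_d (k-1)^{-d} \geq 2^{-c_k w}/(b+1)$.

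Let $\mathcal C_{\ell}$ consist of $\lceil 2b/p_d \rceil \leq 3b/p_d$ independent random points. Some subcube is left uncovered with probability at most $3^b e^{-2b} < 1$. The size bound follows from $3b(b+1) \leq K$.
\end{proof}

\begin{theorem}
\label{small-thm}
Let $3 \leq k \leq 6$, and define
$$
\gamma = \frac{k+1}{k-1}, \qquad \lambda = \frac{c_k - s_k}{c_k - s_k + \gamma}.
$$
For every $\epsilon > 0$, there is a deterministic algorithm for $k$-SAT running in time $O(2^{((1 - \lambda) c_k + \epsilon) n})$.
\end{theorem}
\begin{proof}
By Proposition~\ref{reduce-prop}, it suffices to consider a partitioned formula. We run two procedures.

The first is Algorithm~\ref{search-alg}, for all plans, with budget $M = ((1 - \lambda) c_k + \epsilon) n$. The second goes through all vectors $(\ell_1, \dots, \ell_N) \in \{0, \dots, b\}^N$ with $\sum_i \ell_i \geq \lambda n$. For each of them, and each assignment $\beta \in \mathcal C_{\ell_1} \times \dots \times \mathcal C_{\ell_N}$, it applies Theorem~\ref{ms-thm} with $d = \sum_i d_{\ell_i}$. By Proposition~\ref{cover-prop}, the second procedure takes time
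$$
(b+1)^N K^N 2^{c_k (1 - \lambda) n} 2^{\epsilon n} \poly(n).
$$
By (\ref{b-choice}) and Proposition~\ref{time-prop}, both procedures run in time $2^{((1 - \lambda) c_k + 2 \epsilon) n} \poly(n)$.

Now suppose the formula is satisfiable. Let $\mathcal L_{\ell}$ be the set of points within distance $d_{\ell}$ of $\mathcal C_{\ell}$. These sets form a hitting family, so Lemma~\ref{path-lemma} gives a solution $\alpha$ and a defining set $D$ with $\alpha|_{B_i} \in \mathcal L_{\ell_i}$, where $\ell_i = |D \cap B_i|$.

If $|D| \geq \lambda n$, then $\alpha$ lies in one of the balls searched by the second procedure. Otherwise, since $\gamma > s_k$, we have
$$
(s_k + \epsilon)(n - |D|) + \gamma |D| \leq \bigl( (1 - \lambda) s_k + \lambda \gamma + \epsilon \bigr) n = M.
$$
The last equality uses $\lambda \gamma = (1 - \lambda)(c_k - s_k)$. So condition (B1) holds and the first procedure succeeds. Rescaling $\epsilon$ finishes the proof.
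\end{proof}

The entries of Table~\ref{tab} for $k \leq 6$ are the numbers $(2 - 2/k)^{1 - \lambda}$, rounded up. They are computed from $s_3 \approx 0.3862944$, $s_4 \approx 0.5548181$, $s_5 \approx 0.6502379$ and $s_6 \approx 0.7118243$.

\appendix

\section{Proof of Proposition~\ref{q-prop}}
\label{q-app}
Let $m = k-1$ and $Q(x) = 1 + x + \dots + x^{m-1}$. The function $Q$ is an increasing bijection from $[0,1]$ to $[1, m]$. For $r \in [0, \theta]$ we have $1/(1-r) \in [1, m]$, so there is a unique $q = q(r) \in [0,1]$ with $(1-r) Q(q) = 1$. It depends continuously on $r$, and $q(\theta) = 1$.

The map $x \mapsto r + (1-r) x^m$ is continuous and increasing on $[0,1]$, and it fixes $1$. It fixes a point $x < 1$ iff $1 - x = (1-r)(1 - x^m)$, that is, iff $(1-r) Q(x) = 1$. Hence $q$ is its least fixed point, and the iterates $q_i(r)$ increase to $q$.

Since $q^{m-1}$ is the smallest of the $m$ terms of $Q(q)$, we have
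$$
r = \frac{Q(q) - 1}{Q(q)} = q \Bigl( 1 - \frac{q^{m-1}}{Q(q)} \Bigr) \geq q \Bigl( 1 - \frac{1}{m} \Bigr) = q \theta.
$$

Finally, substitute $r = 1 - 1/Q(x)$, use $1 - x^m = (1-x) Q(x)$, and integrate by parts:
$$
\int_0^{\theta} (1 - q(r)^m) \, dr = \int_0^1 (1-x) \frac{Q'(x)}{Q(x)} \, dx = \int_0^1 \ln Q(x) \, dx.
$$
Here $\ln Q(x) = \ln(1 - x^m) - \ln(1-x)$. The integral of $-\ln(1-x)$ is one, and expanding $\ln(1 - x^m)$ as a power series shows that its integral is $-\sum_{j \geq 1} \frac{1}{j (m j + 1)}$. The total is $s_k$. \qed

\end{document}
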